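\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{lemdef}[thm]{Lemma-Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
{\theoremstyle{definition}\newtheorem{rem}[thm]{Remark}}
{\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}}

\newcommand{\Li}{\mathrm{Li}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\U}{\mathbb U}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\numberwithin{equation}{subsection}

\begin{document}

\title[Hilbert's thirteenth problem for multiple polylogarithms]{Hilbert's thirteenth problem for multiple polylogarithms \\ and volumes of simplices}
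\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a function a $d$-superposition if it is obtained, by composition and by solving nonsingular implicit equations, from polynomials and from arbitrary holomorphic (or $C^\infty$) functions of at most $d$ variables. We prove that a multiple polylogarithm of depth $k$ and weight $w\geq2$ is nowhere a $d$-superposition if $d<\min(k,\lfloor w/2\rfloor)$. By a theorem of Rudenko, this bound is optimal for every index. In particular, no supply of analytic functions of one variable suffices to express $\Li_{2,2}(x,y)$. We also prove that the volume of a spherical or hyperbolic simplex of dimension $m\geq7$ is nowhere a $d$-superposition if $d<\lfloor(m+1)/4\rfloor$. Both results come from a general criterion: we attach algebraic differential forms to the symbol of an iterated integral, and show that for a $d$-superposition they vanish in degrees $>d$. The criterion is obtained from the action of $p$-curvatures on an ultraproduct of differential fields of positive characteristic.
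\end{abstract}
\maketitle

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{The context}

Given a transcendental function of several variables, one may look for the least $d$ such that it can be assembled from algebraic functions and from functions of $d$ variables. This is the form taken, for such a function, by Hilbert's thirteenth problem (see \cite{Hi}, \cite{Vi}). If continuous functions are allowed, $d=1$ always suffices (\cite{Kol}). This is not so for analytic functions. Hilbert saw it by counting Taylor coefficients, and Ostrowski gave the example $\sum_j x^j/j^y$, which satisfies no algebraic partial differential equation (\cite{Os}). More recently, Stepanova constructed differentially algebraic functions which are not superpositions of addition and of analytic functions of one variable (\cite{St1}).

For two classical families, the number of variables can be lowered in a far from obvious way:

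$\bullet$ the multiple polylogarithms (MPLs)
$$
\Li_{\mathbf s}(x_1,\ldots,x_k):=\sum_{0<j_1<\cdots<j_k}\frac{x_1^{j_1}\cdots x_k^{j_k}}{j_1^{s_1}\cdots j_k^{s_k}},
$$
where $\mathbf s=(s_1,\ldots,s_k)\in\mathbb Z_{>0}^k$ has \emph{depth} $k$ and \emph{weight} $w:=s_1+\cdots+s_k$ (see \cite{Go});

$\bullet$ the volume of a simplex of dimension $m$ in spherical or hyperbolic space, viewed as a function of the dihedral angles (the Schl\"afli function, see \cite{Ao}).

MPLs of weight $\leq3$, and volumes in dimension $\leq6$, can be written with the one-variable functions $\log,\Li_2,\Li_3$. In general, one has the following upper bounds:
\begin{itemize}
\item an MPL of weight $w\geq2$ is a linear combination of MPLs of depth $\leq\lfloor w/2\rfloor$ and of products of MPLs of lower weight (\cite{Ru}, Thm. 1.1);
\item the volume of a hyperbolic orthoscheme of dimension $2w-1$ or $2w$ can be expressed through MPLs of weight $w$ with algebraic arguments (\cite{Bo}, and \cite{Ru}, Thm. 1.3).
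\end{itemize}

The known lower bounds concern expressions \emph{by polylogarithms}. The generic MPL of weight $4$ is not a polynomial in classical polylogarithms of rational functions (\cite{Wo}). The old conjecture that volumes reduce to classical polylogarithms fails in dimension $7$ (\cite{Bo}, \cite{We}; see \cite{Ru}, \S1.3 for the history). More generally, Goncharov's coproduct shows that depth $\lfloor w/2\rfloor$ is needed in weight $w$ (\cite{Go}, and \cite{Ru}, \S1.1).

These results leave open the possibility that other special functions, possibly nested in one another, would do better. Depth is by itself no obstruction to this, since hyperlogarithms are functions of one variable and have arbitrary depth. The arguments of Hilbert and Ostrowski do not apply either, as each of our functions solves a linear differential system of finite rank with algebraic coefficients. As far as we are aware, it was not known whether every MPL is a superposition of analytic functions of one variable and of algebraic functions.

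We answer this question, and determine for each MPL the exact number of variables that it requires. The outcome is that arbitrary smooth functions do no better than polylogarithms. The same method gives a lower bound for volumes, which is sharp in hyperbolic space.

\subsection{The main results}\label{sect:results}

\subsubsection{Conventions}
The letter $\F$ stands for $\R$ or $\C$. An $\F$-valued function on an open subset of $\F^n$ is called \emph{regular} if it is $C^\infty$ (for $\F=\R$) or holomorphic (for $\F=\C$). We write $x=(x_1,\ldots,x_n)$ for the coordinates, $\partial_j:=\partial/\partial x_j$ and $\nabla z:=(\partial_1z,\ldots,\partial_nz)$.

\subsubsection{Superpositions}

\begin{defn}\label{def:sup}
Let $d\geq0$. A regular germ $f$ at $x^0\in\F^n$ is a \emph{$d$-superposition} if there are regular germs $y_1=f,y_2,\ldots,y_N$ at $x^0$, and regular germs $\Phi_1,\ldots,\Phi_N$ in the variables $(X,Y)\in\F^n\times\F^N$ at $(x^0,y(x^0))$, such that:

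(a) $\Phi_i(x,y(x))=0$ for all $i$, and the matrix $(\partial\Phi_i/\partial Y_j)_{i,j}$ is invertible at $(x^0,y(x^0))$;

(b) each $\Phi_i$ is either a polynomial, or of the form $Z_0-F(Z_1,\ldots,Z_e)$, where $e\leq d$, the $Z_l$ are among the coordinates $X_j,Y_j$, and $F$ is any regular germ.
\end{defn}

Triangular systems give the finite compositions of functions of $d$ variables and of arithmetic operations. Polynomial systems give all the regular algebraic functions, in any number of variables (\cite{AM}). A composition of $d$-superpositions is a $d$-superposition, and a $d$-superposition at $x^0$ remains one at all nearby points.

\begin{thmA}[see \S\ref{sect:proofs}]
Let $\mathbf s$ have depth $k$ and weight $w\geq2$, and set $r:=\min(k,\lfloor w/2\rfloor)$.

(a) If $d<r$, then no germ of $\Li_{\mathbf s}$ is a $d$-superposition. This holds for all the branches of $\Li_{\mathbf s}$ if $\F=\C$, and for the sum of the series on $]-1,1[^k$ if $\F=\R$.

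(b) For $\F=\C$, $r$ is the least $d$ such that some germ of $\Li_{\mathbf s}$ is a $d$-superposition.
\end{thmA}

For instance, $\Li_{2,2}$ and $\Li_{3,1}$ require functions of two variables, and $\Li_{2,2,2}$ requires functions of three variables. Statement (b) combines (a) with Rudenko's upper bound.

\begin{thmB}[see \S\ref{sect:proofs}]
Let $m\geq7$ and $d<\lfloor(m+1)/4\rfloor$. View the volume of a spherical or hyperbolic simplex of dimension $m$ as a function of its dihedral angles, or of its edge lengths. Then no germ of this function is a $d$-superposition.
\end{thmB}

\begin{rem}
(a) A simplex close to a regular one is cut into orthoschemes by dropping perpendiculars. The two upper bounds recalled above then show that Thm. B is optimal in hyperbolic space.

(b) The probability that $m+1$ standard Gaussian variables with correlations $\rho_{ij}$ are all positive is proportional to the volume of the spherical simplex with dihedral angles $\arccos(-\rho_{ij})$. So Thm. B also applies to this function of the $\rho_{ij}$.
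\end{rem}

\subsubsection{A criterion in terms of symbols}\label{sect:symbols}

Let $x^0\in\C^n$, and let $K$ be the field of meromorphic germs at $x^0$ which are algebraic over $\C(x)$. Set $V:=(K^\times/\C^\times)\otimes\Q$. We write this group additively, and denote by $[g]$ the class of $g$. The following is a form of the usual notion of symbol (see \cite{Ch}, \cite{GSVV}).

\begin{defn}\label{def:symbol}
A holomorphic germ $f$ \emph{has the symbol} $S\in V^{\otimes w}$ if:

(a) for $w=0$, $f$ is the constant $S\in\Q$;

(b) for $w\geq1$, there are finitely many $g_i\in K^\times$, and germs $f_i$ having symbols $S_i\in V^{\otimes w-1}$, such that $\nabla f=\sum_if_i\nabla g_i/g_i$ and $S=\sum_iS_i\otimes[g_i]$.
\end{defn}

A word $\chi_1\cdots\chi_w$ in elements of $\mathrm{Hom}_\Q(V,K)$ is paired with $V^{\otimes w}$ by
$$
\langle v_1\otimes\cdots\otimes v_w,\chi_1\cdots\chi_w\rangle:=\chi_1(v_1)\cdots\chi_w(v_w).
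$$
This extends to Lie brackets by expanding them as commutators. We use two kinds of elements of $\mathrm{Hom}_\Q(V,K)$. The first are the \emph{characters}, i.e. the linear maps $V\to\Q$. The second are the maps $\lambda_D:[g]\mapsto Dg/g$, where $D\in\oplus_jK\partial_j$.

\begin{defn}\label{def:rank}
(a) A \emph{Lie monomial of type $(r,w)$} is an iterated bracket $P(\xi_1,\ldots,\xi_r)$ with $w$ entries, of which $r$ are the variables $\xi_1,\ldots,\xi_r$, each used once, and $w-r$ are characters.

(b) For such a $P$ and for $S\in V^{\otimes w}$, $\omega_P(S)$ is the algebraic $r$-form given by
$$
\omega_P(S)(D_1,\ldots,D_r):=\sum_{\sigma\in\mathfrak S_r}\sgn(\sigma)\,\big\langle S,P(\lambda_{D_{\sigma(1)}},\ldots,\lambda_{D_{\sigma(r)}})\big\rangle.
$$

(c) The \emph{rank} $\rk(S)$ is the largest degree of a nonzero form $\omega_P(S)$, or $0$ if there is none.
\end{defn}

\begin{thmC}[see \S\ref{sect:proofs}]
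Let $f$ be a regular germ. Assume that for some $c\in\C^\times$, $cf$ is a holomorphic germ having the symbol $S$, or the restriction of such a germ to $\R^n$. If $f$ is a $d$-superposition, then $\rk(S)\leq d$.
\end{thmC}

The proof goes as follows. We embed all the functions involved in a large differential field $\U$, and consider its Lie algebra of symmetries $\mathfrak d$. To a family $u$ of at most $d$ elements of $\U$ we attach an ideal $\mathfrak a_u\subset\mathfrak d$, made of the symmetries which may move $u$ but do not deform the functions of $u$. An element lying in all the $\mathfrak a_u$ kills every $d$-superposition.

The difficulty is to find such an element which does not kill $f$. A long commutator with one entry in each relevant ideal is useless here, since the action of $\mathfrak d$ on $f$ is nilpotent. We take for $\U$ an ultraproduct of fields of characteristic $p$, so that $\mathfrak d$ contains the operators $\theta_j=(\partial_j^p)_p$. These span a space of dimension $\leq d$ in \emph{every} quotient $\mathfrak d/\mathfrak a_u$. An expression which is alternating in $d+1$ of them therefore lies in all the $\mathfrak a_u$ at once, and its action on $f$ is given by a form $\omega_P(S)$.

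\subsection{Organization of the paper}

Part 1 contains the proofs. The field $\U$ is built in \S\ref{sect:U}, the ideals $\mathfrak a_u$ are studied in \S\ref{sect:ideals}, and the action of $\mathfrak d$ on iterated integrals is computed in \S\ref{sect:action}. Lower bounds for the ranks of the symbols of MPLs and of volumes are obtained in \S\ref{sect:MPL} and \S\ref{sect:vol}; these two sections do not depend on the three previous ones. Theorems A, B and C are deduced in \S\ref{sect:proofs}.

Part 2 gives an application to analytic complexity (\S\ref{sect:compl}). Two identities in characteristic $p$ are recalled in App. \ref{app}.

\part{Theorems A, B, C and their proofs}

\section{A differential field with $p$-curvature operators}\label{sect:U}

The field $\U$ is defined in \S\ref{sect:defU}. Its two closure properties are proved in \S\ref{sect:closure}, and the operators $\theta_j$ are introduced in \S\ref{sect:theta}. An integer $n\geq1$ is fixed.

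\subsection{The field $\U$}\label{sect:defU}

A \emph{$\Delta$-ring} is a commutative ring with $n$ commuting derivations $\partial_1,\ldots,\partial_n$. Its \emph{constants} are the elements $z$ with $\nabla z=0$. A $\Delta$-field $E$ is \emph{existentially closed} if any finite system of differential polynomial equations and inequations over $E$, which has a solution in some $\Delta$-field containing $E$, has one in $E$. By the usual chain argument, any $\Delta$-field is contained in an existentially closed one. We need the following result, in which the characteristic is not fixed.

\begin{thm}[Pierce, see \cite{Pi}, \S4]\label{thm:pierce}
The theory of fields with $n$ commuting derivations has a model companion. Equivalently, there is a set of first-order sentences whose models are exactly the existentially closed $\Delta$-fields.
\end{thm}

\begin{lemdef}
For each prime $p$, choose an existentially closed $\Delta$-field $U_p$ of characteristic $p$. Let $\U$ be the ultraproduct of the $U_p$ along a nonprincipal ultrafilter, and let $\mathcal C$ be its field of constants. Then $\U$ has characteristic $0$, is existentially closed and is $\aleph_1$-saturated. The fields $\U$ and $\mathcal C$ are algebraically closed.
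\end{lemdef}

\begin{proof}
The first two properties come from \L o\'s's theorem and Thm. \ref{thm:pierce}. The third holds for any such ultraproduct in a countable language (\cite{CK}, Thm. 6.1.1). In characteristic $0$, derivations extend uniquely to algebraic extensions. So $\U$ is algebraically closed, and an element algebraic over $\mathcal C$ is constant.
\end{proof}

\subsection{Embeddings and extension of derivations}\label{sect:closure}

\begin{lem}\label{lem:embed}
Any countable $\Delta$-field $M$ of characteristic $0$ embeds in $\U$.
\end{lem}

\begin{proof}
A maximal differential ideal of the nonzero $\Delta$-ring $M\otimes_\Q\U$ is prime, since this ring contains $\Q$. So $M$ and $\U$ have a common $\Delta$-field extension. Hence any finite set of differential equations and inequations over $\mathbb Z$ which is satisfied by elements of $M$ has a solution in $\U$. By $\aleph_1$-saturation, so has the set of all those satisfied by an enumeration of $M$.
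\end{proof}

A \emph{$\Delta$-derivation} is a derivation which commutes with $\partial_1,\ldots,\partial_n$.

\begin{lem}\label{lem:extend}
If $E$ is a $\Delta$-subfield of $\U$, then any $\Delta$-derivation $E\to\U$ extends to a $\Delta$-derivation $\U\to\U$.
\end{lem}

\begin{proof}
Let $A:=\U[\partial_1,\ldots,\partial_n]$ be the ring of linear differential operators; it is left Noetherian. We first check, by Baer's criterion, that $\U$ is an injective $A$-module.

Let $I$ be a left ideal with generators $B_1,\ldots,B_q$, and let $h:I\to\U$ be $A$-linear. Set $H:=(A\oplus\U)/\{(B,-h(B))\,|\,B\in I\}$, and let $t,\epsilon\in H$ be the classes of $(1,0),(0,1)$. Then $\epsilon\neq0$, $\partial_j\epsilon=0$ and $B_it=h(B_i)\epsilon$. The $\Delta$-ring $\mathrm{Sym}_\U(H)/(\epsilon-1)$ is a polynomial ring over $\U$, and $t$ solves the equations $B_it=h(B_i)$ in its fraction field. So these equations have a solution $t'\in\U$, and $B\mapsto Bt'$ extends $h$ to $A$.

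The space of K\"ahler differentials $\U\otimes_E\Omega_{E/\Q}$ is an $A$-module through $\partial_j(a\,db)=\partial_ja\,db+a\,d(\partial_jb)$. The $A$-linear maps from it to $\U$ are the same as the $\Delta$-derivations $E\to\U$. The $A$-linear map $\U\otimes_E\Omega_{E/\Q}\to\Omega_{\U/\Q}$ is injective because the characteristic is $0$. One concludes by the injectivity of $\U$.
\end{proof}

\subsection{The operators $\theta_j$ and $\varphi$}\label{sect:theta}

\begin{defn}
For $z=(z_p)_p\in\U$, set $\theta_j(z):=(\partial_j^pz_p)_p$ and $\varphi(z):=(z_p^p)_p$.
\end{defn}

The $\theta_j$ play for nonlinear equations the role of the $p$-curvatures of a connection, and statement (b) below corresponds to the $p$-linearity of the latter (see \cite{Ka1}, \S5).

\begin{lem}\label{lem:theta}
(a) $\varphi$ is a field embedding $\U\to\mathcal C$. Each $\theta_j$ is a $\Delta$-derivation of $\U$, and kills every $z$ such that $\nabla z\in\mathcal C^n$.

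(b) Let $c_1,\ldots,c_n\in\U$ and $D:=\sum_jc_j\partial_j$. Then $\sum_j\varphi(c_j)\theta_j$ coincides on $\ker(D)$ with some element of $\sum_j\U\partial_j$.

(c) If $g\in\U^\times$ and $\ell\in\U$ satisfy $\nabla\ell=\nabla g/g$, then $\theta_j\ell=\theta_jg/g-\varphi(\partial_jg/g)$.
\end{lem}

\begin{proof}
In characteristic $p$, the map $z\mapsto z^p$ is a ring morphism with values in the constants, and the $p$-th power of a derivation is a derivation. As $p\geq2$, this gives (a). Statements (b) and (c) are obtained by applying Lem. \ref{lem:charp}(a) and (b) in each $U_p$.
\end{proof}

\section{The Lie algebra $\mathfrak d$ and the ideals $\mathfrak a_u$}\label{sect:ideals}

We construct the ideals $\mathfrak a_u$ in \S\ref{sect:au}, and exhibit elements common to all of them in \S\ref{sect:capelli}.

In \S\ref{sect:ideals} and \S\ref{sect:action}, we fix $x_1,\ldots,x_n\in\U$ with $\partial_ix_j=\delta_{ij}$. We denote by $\mathcal K$ the algebraic closure of $\mathcal C(x_1,\ldots,x_n)$ in $\U$; it is a $\Delta$-subfield.

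\begin{defn}
$\mathfrak d$ is the $\mathcal C$-Lie algebra of all $\Delta$-derivations of $\U$ which vanish on $\mathcal K$.
\end{defn}

By Lem. \ref{lem:theta}(a), $\theta_j$ vanishes on $\mathcal C$ and on the $x_i$, hence on $\mathcal K$. So $\theta_j\in\mathfrak d$. This should be compared with the fact that $p$-curvatures lie in the reduction of the differential Galois Lie algebra (\cite{Ka2}). The other elements of $\mathfrak d$ need not come from the fields $U_p$, and need not commute with the $\theta_j$.

\subsection{The ideals $\mathfrak a_u$}\label{sect:au}

A family $u=(u_1,\ldots,u_e)$ in $\U$, with $e\geq0$, is called \emph{free} if $\nabla u_1,\ldots,\nabla u_e$ are linearly independent over $\U$. For such a family, set
$$
C_u:=\{z\in\U\,|\,\nabla z\in\U\nabla u_1+\cdots+\U\nabla u_e\},
$$
and for $z\in C_u$ define $z_{,i}\in\U$ by $\nabla z=\sum_iz_{,i}\nabla u_i$. As the $\partial_j$ commute, one has $\sum_i\nabla z_{,i}\wedge\nabla u_i=0$. By Cartan's lemma, $z_{,i}\in C_u$, and $z_{,il}:=(z_{,i})_{,l}$ is symmetric in $i,l$.

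\begin{defn}
For $\delta\in\mathfrak d$ and $z\in C_u$, set $\nu_\delta(z):=\delta z-\sum_iz_{,i}\,\delta u_i$. Set $\mathfrak a_u:=\{\delta\in\mathfrak d\,|\,\nu_\delta=0\}$.
\end{defn}

If one thinks of $z$ as $F(u)$, then $\nu_\delta(z)$ is the variation of the outer function $F$. Splitting the variation of a superposition in this way is classical (see \cite{Vi}).

\begin{lem}\label{lem:ideal}
Let $u$ be a free family.

(a) For $\delta\in\mathfrak d$ and $z\in C_u$, one has $\nu_\delta(z)\in C_u$ and $\nu_\delta(z)_{,i}=\nu_\delta(z_{,i})$.

(b) The map $\delta\mapsto\nu_\delta$ is a morphism of $\mathcal C$-Lie algebras $\mathfrak d\to\mathrm{End}_{\mathcal C}(C_u)$. So $\mathfrak a_u$ is an ideal of $\mathfrak d$.

(c) Let $\delta\in\mathfrak a_u$. If $z_l\in C_u$ and $c_l\in\U$ satisfy $\sum_lc_l\nabla z_l=0$, then $\sum_lc_l\,\delta z_l=0$.
\end{lem}

\begin{proof}
(a) Applying $\delta$ to $\nabla z=\sum_iz_{,i}\nabla u_i$ gives $\nabla\delta z=\sum_i\delta(z_{,i})\nabla u_i+\sum_iz_{,i}\nabla\delta u_i$. Hence
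$$
\nabla\nu_\delta(z)=\sum_i\delta(z_{,i})\nabla u_i-\sum_l\delta u_l\,\nabla z_{,l}=\sum_i\Big(\delta(z_{,i})-\sum_lz_{,il}\,\delta u_l\Big)\nabla u_i=\sum_i\nu_\delta(z_{,i})\nabla u_i.
$$

(b) Apply $\delta'\in\mathfrak d$ to $\delta z=\nu_\delta(z)+\sum_iz_{,i}\delta u_i$. By (a), one gets
$$
\delta'\delta z=\nu_{\delta'}\nu_\delta(z)+\sum_i\big(\nu_\delta(z_{,i})\delta'u_i+\nu_{\delta'}(z_{,i})\delta u_i\big)+\sum_{i,l}z_{,il}\,\delta u_i\,\delta'u_l+\sum_iz_{,i}\,\delta'\delta u_i.
$$
The two middle terms are symmetric in $\delta,\delta'$. Antisymmetrization gives $\nu_{[\delta',\delta]}=[\nu_{\delta'},\nu_\delta]$.

(c) For $z\in C_u$ one has $\delta z=\sum_iz_{,i}\delta u_i$, which is a $\U$-linear function of $\nabla z$.
\end{proof}

\subsection{Alternating expressions in the $\theta_j$}\label{sect:capelli}

\begin{lem}\label{lem:rank}
Let $u$ be a free family with $e$ elements. Then the images of $\theta_1,\ldots,\theta_n$ in $\mathfrak d/\mathfrak a_u$ span a $\mathcal C$-vector space of dimension $\leq e$.
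\end{lem}

\begin{proof}
Let $H\subset\U^n$ be the space of all $c$ such that $D_c:=\sum_jc_j\partial_j$ kills $u_1,\ldots,u_e$. It has dimension $n-e$. If $c\in H$, then $D_c$ kills $C_u$. By Lem. \ref{lem:theta}(b), the element $\delta:=\sum_j\varphi(c_j)\theta_j$ of $\mathfrak d$ coincides on $C_u$ with some $D'\in\sum_j\U\partial_j$. As $u_i\in C_u$, one gets $\nu_\delta(z)=D'z-\sum_iz_{,i}D'u_i=0$ for all $z\in C_u$. So $\delta\in\mathfrak a_u$.

The kernel of the map $\mathcal C^n\to\mathfrak d/\mathfrak a_u$ defined by the $\theta_j$ thus contains $\varphi(H)$. Since $\varphi$ takes a nonzero minor to a nonzero minor, this kernel has dimension $\geq n-e$.
\end{proof}

The next statement says that the $\theta_j$ satisfy identities of Capelli type (see \cite{Ra}) modulo $\mathfrak a_u$.

\begin{prop}\label{prop:capelli}
Let $Q(\xi_1,\ldots,\xi_r)$ be an iterated bracket of the variables $\xi_i$, each used once, and of elements of $\mathfrak d$. For any $j_1,\ldots,j_r\in\{1,\ldots,n\}$, the element
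\begin{equation}\label{eq:T}
T:=\sum_{\sigma\in\mathfrak S_r}\sgn(\sigma)\,Q(\theta_{j_{\sigma(1)}},\ldots,\theta_{j_{\sigma(r)}})
\end{equation}
belongs to $\mathfrak a_u$ for every free family $u$ with fewer than $r$ elements.
\end{prop}

\begin{proof}
By Lem. \ref{lem:ideal}(b), the antisymmetrization of $Q$ induces an alternating $\mathcal C$-multilinear map $(\mathfrak d/\mathfrak a_u)^r\to\mathfrak d/\mathfrak a_u$. The image of $T$ is its value on $r$ vectors which are linearly dependent by Lem. \ref{lem:rank}.
\end{proof}

\section{The action of $\mathfrak d$ on iterated integrals}\label{sect:action}

We treat logarithms in \S\ref{sect:logs}, and pass to arbitrary weight in \S\ref{sect:higher}. Set $\mathcal V:=(\mathcal K^\times/\mathcal C^\times)\otimes\Q$. Defs. \ref{def:symbol} and \ref{def:rank} make sense for elements of $\U$, with $(K,V)$ replaced by $(\mathcal K,\mathcal V)$, and we use them in this sense.

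\subsection{The action on logarithms}\label{sect:logs}

For $g\in\mathcal K^\times$, the system $\nabla\ell=\nabla g/g$ can be solved by adjoining one indeterminate to $\U$. So it has a solution $\log g\in\U$, which is unique up to a constant. For $\delta\in\mathfrak d$, one has $\nabla\delta(\log g)=\delta(\nabla g/g)=0$. We thus get a $\Q$-linear map
$$
\chi_\delta:\mathcal V\to\mathcal C,\qquad[g]\mapsto\delta(\log g).
$$

\begin{lem}\label{lem:logs}
(a) One has $\chi_{\theta_j}=-\varphi\circ\lambda_{\partial_j}$.

(b) Let $\eta:\mathcal V\to\Q$ be a character and let $\mathcal V_0\subset\mathcal V$ be a finite-dimensional subspace. There exists $\delta\in\mathfrak d$ such that $\chi_\delta=\eta$ on $\mathcal V_0$.
\end{lem}

\begin{proof}
(a) This is Lem. \ref{lem:theta}(c), as $\theta_j$ vanishes on $\mathcal K$.

(b) Choose a basis $[g_1],\ldots,[g_t]$ of $\mathcal V_0$ and set $\ell_i:=\log g_i$. We claim that the $\ell_i$ are algebraically independent over $\mathcal K$. The fields $\mathcal K$ and $\U$ have the same constants, and $\nabla\ell_i\in\mathcal K^n$. So by the Kolchin--Ostrowski theorem (\cite{Ko}), an algebraic dependence would give $\sum_ic_i\ell_i=h\in\mathcal K$ with $c_i\in\mathcal C$ not all zero.

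Then $\sum_ic_i\,dg_i/g_i=dh$ on a smooth projective model of the function field $\mathcal C(x,g_1,\ldots,g_t,h)$. An exact rational form has no simple pole, so $\sum_ic_i\,\mathrm{ord}_Z(g_i)=0$ for each prime divisor $Z$. But the divisors of the $g_i$ are linearly independent over $\Q$, hence over $\mathcal C$. This proves the claim.

Let $\delta$ be the derivation of $\mathcal K(\ell_1,\ldots,\ell_t)$ which vanishes on $\mathcal K$ and takes $\ell_i$ to $\eta[g_i]$. The derivations $[\delta,\partial_j]$ vanish on $\mathcal K$ and on the $\ell_i$, so $\delta$ is a $\Delta$-derivation. It extends to $\U$ by Lem. \ref{lem:extend}.
\end{proof}

\subsection{The action in higher weight}\label{sect:higher}

The following lemma is an infinitesimal version of the pairing between iterated integrals and powers of the augmentation ideal of the fundamental group (see \cite{Ch}, and \cite{EZ} for holomorphic functions on curves).

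\begin{lem}\label{lem:pairing}
If $f\in\U$ has the symbol $S\in\mathcal V^{\otimes w}$ and $\delta_1,\ldots,\delta_w\in\mathfrak d$, then
$$
\delta_w\cdots\delta_1f=\langle S,\chi_{\delta_1}\cdots\chi_{\delta_w}\rangle.
$$
\end{lem}

\begin{proof}
This is clear for $w=0$. Let $w\geq1$, take $f_i,g_i,S_i$ as in Def. \ref{def:symbol}(b), and set $h:=\delta_{w-1}\cdots\delta_1f$. By induction, $\delta_{w-1}\cdots\delta_1f_i$ is the constant $c_i:=\langle S_i,\chi_{\delta_1}\cdots\chi_{\delta_{w-1}}\rangle$. The elements of $\mathfrak d$ are $\mathcal K$-linear and commute with $\nabla$, so $\nabla h=\sum_ic_i\nabla g_i/g_i$. Hence $h-\sum_ic_i\log g_i$ is a constant, and $\delta_wh=\sum_ic_i\,\chi_{\delta_w}[g_i]$.
\end{proof}

\begin{prop}\label{prop:main}
Let $f\in\U$ have the symbol $S\in\mathcal V^{\otimes w}$. Let $P$ be a Lie monomial of type $(r,w)$ and let $j_1,\ldots,j_r\in\{1,\ldots,n\}$. There exists $T\in\mathfrak d$ such that:

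(a) $T\in\mathfrak a_u$ for every free family $u$ with fewer than $r$ elements;

(b) $Tf=\pm\,\varphi\big(\omega_P(S)(\partial_{j_1},\ldots,\partial_{j_r})\big)$.
\end{prop}

\begin{proof}
Choose a finite-dimensional $\mathcal V_0$ with $S\in\mathcal V_0^{\otimes w}$. Let $Q$ be obtained from $P$ by replacing each character with an element of $\mathfrak d$ given by Lem. \ref{lem:logs}(b). Define $T$ by \eqref{eq:T}. Then (a) is Prop. \ref{prop:capelli}.

Reversing all the words multiplies a Lie polynomial of degree $w$ by $(-1)^{w-1}$. So Lems. \ref{lem:pairing} and \ref{lem:logs} give
$$
Tf=(-1)^{w-1+r}\sum_\sigma\sgn(\sigma)\,\big\langle S,P(\varphi\circ\lambda_{\partial_{j_{\sigma(1)}}},\ldots,\varphi\circ\lambda_{\partial_{j_{\sigma(r)}}})\big\rangle.
$$
The coefficients of $S$ and the values of the characters are rational, hence fixed by $\varphi$. As $\varphi$ is a ring morphism, (b) follows.
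\end{proof}

\section{The rank of the symbol of a multiple polylogarithm}\label{sect:MPL}

The symbol $S_{\mathbf s}$ of $\Li_{\mathbf s}$ is described in \S\ref{sect:states}. Its rank is bounded from below in \S\ref{sect:large} when $w\geq2k$, and the remaining case is reduced to this one in \S\ref{sect:merge}. Here $n=k$.

\subsection{The symbol $S_{\mathbf s}$}\label{sect:states}

An \emph{interval} is a nonempty set $\alpha$ of consecutive elements of $\{1,\ldots,k\}$; we set $x_\alpha:=\prod_{i\in\alpha}x_i$.

\begin{defn}
(a) A \emph{state} is a list $v=(\beta_1,\ldots,\beta_l;t_1,\ldots,t_l)$, where the $t_i$ are positive integers and the $\beta_i$ are intervals, such that $\min\beta_{i+1}=\max\beta_i+1$ and $k\in\beta_l$. Its \emph{length} is $l$ and its \emph{weight} is $\sum_it_i$. The state of length $0$ is denoted by $\emptyset$.

(b) $L_iv$ is obtained from $v$ by lowering $t_i$ by $1$. It is $0$ if $t_i=1$, and we set $L_0v=L_{l+1}v=0$.

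(c) If $t_i=1$, then $R_i^\pm v$ is obtained from $v$ by deleting $(\beta_i,t_i)$ and replacing $\beta_{i\pm1}$ with $\beta_{i\pm1}\cup\beta_i$. Here $R_1^-$ only deletes $(\beta_1,t_1)$, and $R_l^+v=0$. If $t_i>1$, then $R_i^\pm v=0$.
\end{defn}

We work in the $\Q$-vector space spanned by the states. Set $\Li(v):=\Li_{t_1,\ldots,t_l}(x_{\beta_1},\ldots,x_{\beta_l})$ and $\Li(\emptyset):=1$. Differentiate the series termwise, using $\sum_{j'<j<j''}y^{j-1}=(y^{j'}-y^{j''-1})/(1-y)$ when $t_i=1$. This gives
$$
d\Li(v)=\sum_{i=1}^l\Big(\Li\big((L_i-R_i^+)v\big)\,d\log x_{\beta_i}+\Li\big((R_i^+-R_i^-)v\big)\,d\log(1-x_{\beta_i})\Big).
$$
Therefore, outside the divisors $x_i=0$ and $x_\alpha=1$, every branch of $\Li(v)$ has the symbol $S(v)$ defined by $S(\emptyset)=1$ and
\begin{equation}\label{eq:rec}
S(v)=\sum_{i=1}^l\Big(S\big((L_i-R_i^+)v\big)\otimes[x_{\beta_i}]+S\big((R_i^+-R_i^-)v\big)\otimes[1-x_{\beta_i}]\Big).
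\end{equation}
We set $v_{\mathbf s}:=(\{1\},\ldots,\{k\};s_1,\ldots,s_k)$ and $S_{\mathbf s}:=S(v_{\mathbf s})$.

\subsection{The case $w\geq2k$}\label{sect:large}

The classes $[x_i]$ and $[1-x_\alpha]$ are linearly independent in $V$. Choose characters $e_i$ and $f_\alpha$ dual to them. Let $\mathfrak e$ be the span of the $e_i$, and set $e:=e_1+\cdots+e_k$. For $\xi\in\mathfrak e$, write $\xi(\alpha):=\xi[x_\alpha]$; thus $e(\alpha)=|\alpha|$.

Define operators by
$$
\tilde\xi v:=\sum_i\xi(\beta_i)L_iv,\qquad
\tilde f_\alpha v:=\begin{cases}(R_i^+-R_i^-)v&\text{if }\alpha=\beta_i,\\0&\text{if $\alpha$ is not an interval of $v$.}\end{cases}
$$
We extend the tilde to noncommutative polynomials in the $f_\alpha$ and in the elements of $\mathfrak e$.

\begin{lem}\label{lem:tilde}
Let $\chi_1\cdots\chi_w$ be a word in which $k$ letters are of the form $f_\alpha$ and the others lie in $\mathfrak e$. Then $\tilde\chi_1\cdots\tilde\chi_wv_{\mathbf s}=\langle S_{\mathbf s},\chi_1\cdots\chi_w\rangle\,\emptyset$.
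\end{lem}

\begin{proof}
By \eqref{eq:rec}, the equality holds if each $\tilde\xi$ is replaced with $v\mapsto\tilde\xi v-\sum_i\xi(\beta_i)R_i^+v$. The additional term lowers the length by $1$, as does each $\tilde f_\alpha$, while $\tilde\xi$ preserves the length. As $v_{\mathbf s}$ has length $k$, the additional terms contribute nothing.
\end{proof}

For $m\geq1$ and $\xi\in\mathfrak e$, set $E_{\alpha,m}(\xi):=[\cdots[[f_\alpha,\xi],e],\ldots,e]$, where $e$ occurs $m-1$ times.

\begin{lem}\label{lem:E}
Let $v$ be a state. Then $\tilde E_{\alpha,m}(\xi)v=0$ if $\alpha$ is not an interval of $v$. If $\alpha=\beta_i$, then
\begin{equation}\label{eq:E}
\tilde E_{\alpha,m}(\xi)v=\xi(\alpha)|\alpha|^{m-1}\Big(R_i^+(L_i-L_{i+1})^mv-R_i^-(L_i-L_{i-1})^mv\Big).
\end{equation}
Each of the two terms is a multiple of a single state.
\end{lem}

\begin{proof}
The operator $\tilde\xi$ does not change the intervals, which gives the first statement. Consider now the states having the same intervals as $v$. The operator $R_i^\pm$ removes $\alpha$ and adds it to the neighbouring interval, so on these states
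$$
R_i^\pm\tilde\xi-\tilde\xi R_i^\pm=\xi(\alpha)R_i^\pm(L_i-L_{i\pm1}).
$$
The $L_j$ commute with each other and with $\tilde e$, so \eqref{eq:E} follows by induction on $m$. In the binomial expansion of $(L_i-L_{i\pm1})^m$, only the term containing $L_i^{t_i-1}$ can survive the application of $R_i^\pm$.
\end{proof}

\begin{prop}\label{prop:large}
If $w\geq2k$, then $\omega_P(S_{\mathbf s})\neq0$ for some Lie monomial $P$ of type $(k,w)$.
\end{prop}

\begin{proof}
\emph{Step 1: construction of $P$.} We define states $v_k=v_{\mathbf s},v_{k-1},\ldots,v_0=\emptyset$, such that $v_j$ has length $j$ and satisfies $\sum_i(t_i-2)\geq0$. Suppose that $v_j$ is given, with $j\geq1$.
\begin{itemize}
\item If some exponent of $v_j$ is $1$, then another one is $\geq2$. So one can choose $i$ and a sign such that $t_i=1$ and $t_{i\pm1}\geq2$. Set $\alpha_j:=\beta_i$, $m_j:=1$ and $v_{j-1}:=R_i^\pm L_{i\pm1}v_j$.
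\item If all the exponents are $\geq2$, set $\alpha_j:=\beta_1$, $m_j:=t_1-1$ and $v_{j-1}:=R_1^-L_1^{m_j}v_j$.
\end{itemize}
In both cases the inequality is preserved, and the weight drops by $m_j+1$. Set $E_j:=E_{\alpha_j,m_j}(\xi_j)$. Then
$$
P(\xi_1,\ldots,\xi_k):=[\cdots[[E_1,E_2],E_3],\ldots,E_k]
$$
is a Lie monomial of type $(k,w)$. For example, $\mathbf s=(2,2)$ gives $P=[[f_{\{2\}},\xi_1],[f_{\{1\}},\xi_2]]$.

\emph{Step 2: one has $\det(e_i(\alpha_j))_{i,j}\neq0$.} Identify an interval with its indicator vector in $\Q^k$. The intervals of $v_j$ lie in the span of $\alpha_j$ and of the intervals of $v_{j-1}$. The intervals of $v_k$ span $\Q^k$, so $\alpha_1,\ldots,\alpha_k$ is a basis of $\Q^k$. In particular, the $\alpha_j$ are distinct.

\emph{Step 3: for $\xi_1,\ldots,\xi_k\in\mathfrak e$, one has $\tilde E_1\cdots\tilde E_kv_{\mathbf s}=c\prod_j\xi_j(\alpha_j)\,\emptyset$, where $c\in\Q^\times$ does not depend on the $\xi_j$.} By Lem. \ref{lem:E}, the left-hand side is a sum over chains of states $v'_k=v_{\mathbf s},\ldots,v'_0=\emptyset$, where $v'_{j-1}$ arises from $v'_j$ through one of the two terms of \eqref{eq:E} for $(\alpha_j,m_j)$. The chain $(v_j)_j$ contributes a nonzero multiple of $\prod_j\xi_j(\alpha_j)$. Let us show that there is no other chain.

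The intervals of $v'_j$ are determined by those of $v'_{j-1}$. Indeed, if $\alpha_j$ is contained in an interval of $v'_{j-1}$, this interval is cut into $\alpha_j$ and its complement; otherwise $\alpha_j$ is added on the left. By increasing induction, $v'_j$ and $v_j$ have the same intervals for all $j$. The two terms of \eqref{eq:E} lead to different lists of intervals, and each is a multiple of one state. So $v'_j=v_j$ for all $j$, by decreasing induction.

\emph{Step 4: if $\pi\in\mathfrak S_k$ and $\pi(1)\neq1$, then $\tilde E_{\pi(1)}\cdots\tilde E_{\pi(k)}v_{\mathbf s}=0$.} Consider a chain of states from $v_{\mathbf s}$ to $\emptyset$ in which $\alpha_{\pi(k)},\ldots,\alpha_{\pi(1)}$ are removed in turn. Each nonempty state has exactly one interval containing $k$. This interval can only grow along the chain, and in the state of length $1$ it is $\alpha_{\pi(1)}$. So $\alpha_{\pi(1)}$ is the largest of those $\alpha_j$ which contain $k$. Applied to the chain $(v_j)_j$, this shows that this largest interval is $\alpha_1$. Hence $\pi(1)=1$.

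\emph{Step 5: conclusion.} In the expansion of $P$ into products of the $E_j$, the only product starting with $E_1$ is $E_1\cdots E_k$. By Lem. \ref{lem:tilde} and Steps 3 and 4,
$$
\langle S_{\mathbf s},P(\xi_1,\ldots,\xi_k)\rangle=c\prod_j\xi_j(\alpha_j)\qquad\text{for all }\xi_1,\ldots,\xi_k\in\mathfrak e.
$$
Set $D_i:=x_i\partial_i$. On the classes $[x_j]$ and $[1-x_\alpha]$, the values of $\lambda_{D_i}$ are rational functions which are regular at $x=0$, and they agree there with the values of $e_i$. So $\omega_P(S_{\mathbf s})(D_1,\ldots,D_k)$ is a rational function which is regular at $0$. Its value at $0$ is $c\det(e_i(\alpha_j))$, which is nonzero by Step 2.
\end{proof}

\subsection{The general case}\label{sect:merge}

We pass to the coordinates $a_i:=(x_i\cdots x_k)^{-1}$, and agree that $[0]:=0$. For a word $b=(b_1,\ldots,b_w)$ in the letters $0,a_1,\ldots,a_k$, set $b_0:=0$ and $b_{w+1}:=1$. Define $I(b)\in V^{\otimes w}$ by $I(b)=1$ if $w=0$, and otherwise by
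\begin{equation}\label{eq:I}
I(b)=\sum_{j=1}^wI(b_1,\ldots,\widehat{b_j},\ldots,b_w)\otimes\big([b_{j+1}-b_j]-[b_{j-1}-b_j]\big).
\end{equation}
To a state $v$ we attach the word $b(v)$ made of the blocks $(a_{\min\beta_i},0,\ldots,0)$, the $i$-th block having length $t_i$.

\begin{lem}[see also \cite{Go}, \S2]\label{lem:word}
For a state $v$ of length $l$, one has $S(v)=(-1)^lI(b(v))$.
\end{lem}

\begin{proof}
Let $\epsilon_i$ be $1$ if $t_i=1$ and $0$ otherwise, and set $\epsilon_0:=0$. In \eqref{eq:I}, deleting a zero of the $i$-th block gives the word $b(L_iv)$, with total coefficient $[x_{\beta_i}]$. Deleting the first letter of the $i$-th block has the coefficient
$$
\epsilon_i[1-x_{\beta_i}]-\epsilon_{i-1}\big([1-x_{\beta_{i-1}}]-[x_{\beta_{i-1}}]\big).
$$
It gives the word $b(R_i^-v)$ if $\epsilon_i=1$, and the word $b(R_{i-1}^+v)$ if $\epsilon_{i-1}=1$. So $(-1)^lI(b(v))$ satisfies \eqref{eq:rec}.
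\end{proof}

\begin{prop}\label{prop:MPL}
If $w\geq2$, then $\rk(S_{\mathbf s})\geq\min(k,\lfloor w/2\rfloor)$.
\end{prop}

\begin{proof}
By Prop. \ref{prop:large}, we may assume that $r:=\lfloor w/2\rfloor<k$. Set $\mathbf s':=(s_1,\ldots,s_{r-1},s_r+\cdots+s_k)$, and express $S_{\mathbf s'}$ in the coordinates $a_1,\ldots,a_r$. Denote by a bar the substitution $a_{r+1}=\cdots=a_k=0$. It takes the word of $\mathbf s$ to the word of $\mathbf s'$.

The classes $[a_i]$, $[1-a_i]$ and $[a_i-a_j]$, for $i<j$, are linearly independent. So there is a linear endomorphism $\tau$ of $V$ such that $\tau[b-b']=[\bar b-\bar b']$ for all $b,b'\in\{0,1,a_1,\ldots,a_k\}$. By \eqref{eq:I} and Lem. \ref{lem:word}, $\tau^{\otimes w}S_{\mathbf s}=\pm S_{\mathbf s'}$.

Set $D_i:=\partial/\partial a_i$ for $i\leq r$. If $\gamma$ is one of the above classes, then the substitution is defined on the rational function $\lambda_{D_i}(\gamma)$, and takes it to $\lambda_{D_i}(\tau\gamma)$.

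By Prop. \ref{prop:large}, there is a $P'$ of type $(r,w)$ such that $\omega_{P'}(S_{\mathbf s'})$ is a nonzero $r$-form in $a_1,\ldots,a_r$. Let $P$ be obtained from $P'$ by composing its characters with $\tau$. Then the substitution takes $\omega_P(S_{\mathbf s})(D_1,\ldots,D_r)$ to $\pm\omega_{P'}(S_{\mathbf s'})(D_1,\ldots,D_r)$, which is nonzero.
\end{proof}

\section{The rank of the symbol of the volume}\label{sect:vol}

In \S\ref{sect:schlafli}, we read off the symbol of the volume from Schl\"afli's formula, as in \cite{Ao}. Its rank is bounded from below in \S\ref{sect:volrank}.

\subsection{The symbol $S_m$}\label{sect:schlafli}

Let $\kappa=1$ in the spherical case and $\kappa=-1$ in the hyperbolic case. Equip $\R^{m+1}$ with a Euclidean, resp. Lorentzian, inner product. A simplex is given by a basis $v_0,\ldots,v_m$, which lies in the future cone if $\kappa=-1$. We do not normalize the $v_i$. The entries $x_{ij}$, $i\leq j$, of their Gram matrix then vary in an open set, and we take them as our variables.

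For $J\subset\{0,\ldots,m\}$, let $\vol_J$ be the volume of the face with vertex set $J$, with $\vol_J:=1$ if $|J|\leq1$. Write $I\prec J$ if $I\subset J$ and $|J\smallsetminus I|=2$. In that case, let $\psi_{I,J}$ be the dihedral angle of the face $J$ along $I$ if $I\neq\emptyset$, and the length of the edge $J$ if $I=\emptyset$. Then $\vol_J=\psi_{\emptyset,J}$ if $|J|=2$, and Schl\"afli's formula (see \cite{Mi}) states that
\begin{equation}\label{eq:schlafli}
d\,\vol_J=\frac{\kappa}{|J|-2}\sum_{I\prec J}\vol_I\,d\psi_{I,J}\qquad\text{if }|J|\geq3.
\end{equation}
Set $g_{I,J}:=\exp(2\psi_{I,J})$ if $\kappa=-1$ and $I=\emptyset$, and $g_{I,J}:=\exp(2\sqrt{-1}\,\psi_{I,J})$ otherwise.

\begin{lem}\label{lem:letters}
(a) Let $I\prec J$ and $J\smallsetminus I=\{i,j\}$. Then $g_{I,J}$ is an algebraic function of the variables with both indices in $J$, and $\partial g_{I,J}/\partial x_{ij}\neq0$.

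(b) The classes $[g_{I,J}]$, for $I\prec J$, are linearly independent in $V$.
\end{lem}

\begin{proof}
Let $G_I$ be the principal minor of the Gram matrix indexed by $I$, with $G_\emptyset=1$. Project $v_i$ and $v_j$ on the orthogonal complement of the span of the $v_l$, $l\in I$. The Gram matrix of the two projections is
$$
\frac1{G_I}\begin{pmatrix}G_{I\cup i}&\mu\\ \mu&G_{I\cup j}\end{pmatrix},
$$
where $\mu$ is a polynomial such that $\mu-G_Ix_{ij}$ does not involve $x_{ij}$. Its determinant is $G_J/G_I$, so $G_{I\cup i}G_{I\cup j}-\mu^2=G_IG_J$.

The number $\psi_{I,J}$ is the angle, or the hyperbolic distance, between the two projections. Hence $g_{I,J}+g_{I,J}^{-1}+2=4\mu^2/(G_{I\cup i}G_{I\cup j})$, which implies (a). Solving this equation gives
$$
g_{I,J}=\frac{\mu+\rho_{I,J}}{\mu-\rho_{I,J}},\qquad\text{where }\rho_{I,J}^2=-G_IG_J.
$$

The $G_I$, for $I\neq\emptyset$, are pairwise non-proportional irreducible polynomials. So the $G_IG_J$, for $I\prec J$, have pairwise distinct classes modulo squares in $\C(x)^\times$. The Galois group over $\C(x)$ of the field generated by the $\rho_{I,J}$ therefore acts on them through pairwise distinct homomorphisms to $\{\pm1\}$. It acts on $[g_{I,J}]$ through the same homomorphism as on $\rho_{I,J}$, and $[g_{I,J}]\neq0$ by (a). This proves (b).
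\end{proof}

Set $w:=\lfloor(m+1)/2\rfloor$. A \emph{flag} is a chain $J_0\prec J_1\prec\cdots\prec J_w=\{0,\ldots,m\}$; it satisfies $|J_0|\leq1$. When \eqref{eq:schlafli} is written in terms of the $d\log g_{I,J}$, the constant factor depends only on $|J|$ and $\kappa$. So a nonzero complex multiple of the volume of the simplex has the symbol
$$
S_m:=\sum_{\text{flags}}[g_{J_0,J_1}]\otimes[g_{J_1,J_2}]\otimes\cdots\otimes[g_{J_{w-1},J_w}].
$$

\subsection{A lower bound for $\rk(S_m)$}\label{sect:volrank}

\begin{prop}\label{prop:vol}
For $m\geq3$, one has $\rk(S_m)\geq\lfloor(m+1)/4\rfloor$.
\end{prop}

\begin{proof}
Set $r:=\lfloor w/2\rfloor=\lfloor(m+1)/4\rfloor$, and fix a flag $(I_t)_t$. By Lem. \ref{lem:letters}(b), there is for each $t$ a character $\eta_t$ which is $1$ on $[g_{I_{t-1},I_t}]$ and $0$ on all the other $[g_{I,J}]$. Set $z_t:=\eta_t$ for $t$ odd and $z_t:=\xi_{t/2}$ for $t$ even. Then $P:=[\cdots[[z_1,z_2],z_3],\ldots,z_w]$ has type $(r,w)$.

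The class $[g_{I_0,I_1}]$ occurs in $S_m$ only as a first factor. The only word of $P$ which starts with $z_1$ is $z_1\cdots z_w$. So $\langle S_m,P\rangle=\langle S_m,z_1\cdots z_w\rangle$. A flag $(J_t)_t$ contributes to this pairing only if $(J_{t-1},J_t)=(I_{t-1},I_t)$ for all odd $t$, that is, only if it is the flag $(I_t)_t$. Therefore
$$
\omega_P(S_m)=d\log g_{I_1,I_2}\wedge d\log g_{I_3,I_4}\wedge\cdots\wedge d\log g_{I_{2r-1},I_{2r}}.
$$
By Lem. \ref{lem:letters}(a), each of these functions depends on a variable which does not occur in the preceding ones. So this form is nonzero.
\end{proof}

\section{Proof of Theorems A, B, C}\label{sect:proofs}

\subsection{Proof of Theorem C}

Let $(y_j)_j$ and $(\Phi_i)_i$ be as in Def. \ref{def:sup}. Let $P$ be a Lie monomial of type $(r,w)$ with $r>d$, and let $j_1,\ldots,j_r\in\{1,\ldots,n\}$. We must show that $h:=\omega_P(S)(\partial_{j_1},\ldots,\partial_{j_r})$ is zero.

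Replace each germ by its Taylor series at $x^0$. This is compatible with sums, products and derivatives, and it is injective on holomorphic germs. In the fraction field of $\C[[x-x^0]]$, let $M$ be the $\Delta$-subfield generated over $\Q$ by the following finite set:
\begin{itemize}
\item the $x_j$, the $y_j$, the constant $c$, and the coefficients of those $\Phi_i$ which are polynomials;
\item for each $\Phi_i$ of the form $Z_0-F(Z_1,\ldots,Z_e)$, the germs $c_l:=(\partial F/\partial Z_l)(z_1,\ldots,z_e)$, where $z_l$ is the germ $x_j$ or $y_j$ corresponding to $Z_l$;
\item all the $f_i$ and $g_i$ which occur when Def. \ref{def:symbol} is applied recursively to $cf$, and the complex coefficients of an algebraic equation for each $g_i$ over $\C(x)$.
\end{itemize}
By Lem. \ref{lem:embed}, we may regard $M$ as a $\Delta$-subfield of $\U$. We apply \S\S\ref{sect:ideals} and \ref{sect:action} with the elements $x_j$ of $M$.

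The $g_i$ then belong to $\mathcal K$. Since $M\cap\mathcal C$ is the set of complex numbers lying in $M$, the $g_i$ satisfy the same multiplicative relations modulo $\mathcal C^\times$ as modulo $\C^\times$. So the span of their classes in $V$ is identified with a subspace of $\mathcal V$. We transport $S$ and the characters of $P$ through this identification, and extend these characters to $\mathcal V$. Then $cf\in\U$ has the symbol $S$.

By Prop. \ref{prop:main}, there is a $T\in\mathfrak d$ which lies in $\mathfrak a_u$ for all free families $u$ with at most $d$ elements, and such that $c\,Tf=\pm\varphi(h)$. We claim that
\begin{equation}\label{eq:lin}
\sum_j\frac{\partial\Phi_i}{\partial Y_j}(x,y)\cdot Ty_j=0\qquad\text{for all }i.
\end{equation}
If $\Phi_i$ is a polynomial, apply $T$ to $\Phi_i(x,y)=0$, and use that $T$ kills the constants and the $x_j$. Otherwise, the chain rule gives $\nabla z_0=\sum_lc_l\nabla z_l$. Let $u$ be a maximal free subfamily of $(z_1,\ldots,z_e)$. Then $z_0,\ldots,z_e\in C_u$ and $T\in\mathfrak a_u$. By Lem. \ref{lem:ideal}(c), $Tz_0=\sum_lc_l\,Tz_l$. Since $Tx_j=0$, this is \eqref{eq:lin}.

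The determinant of the system \eqref{eq:lin} is a power series with nonzero constant term, hence a nonzero element of $M$. So $Ty_j=0$ for all $j$. In particular $Tf=0$, whence $\varphi(h)=0$ and $h=0$. \qed

\subsection{Proof of Theorem A}

Suppose that a germ of $\Li_{\mathbf s}$ is a $d$-superposition. After a small move, we may assume that its base point lies outside the divisors $x_i=0$ and $x_\alpha=1$. The germ then has the symbol $S_{\mathbf s}$ (see \S\ref{sect:states}). Thm. C and Prop. \ref{prop:MPL} give $d\geq r$, which is (a).

The function $\Li_{\mathbf s}$ is trivially a $k$-superposition. By \cite{Ru}, Thm. 1.1 and induction on the weight, it is also a $\lfloor w/2\rfloor$-superposition at a general point. Together with (a), this gives (b). \qed

\subsection{Proof of Theorem B}

As $\lfloor(m+1)/4\rfloor\geq2$, we may assume that $d\geq1$. The dihedral angles and the edge lengths are $1$-superpositions in the variables $x_{ij}$, since their cosines or hyperbolic cosines are algebraic. So if a germ of the volume is a $d$-superposition in the angles or in the lengths, then a germ of the volume is a $d$-superposition in the $x_{ij}$. Thm. C and Prop. \ref{prop:vol} then give $d\geq\lfloor(m+1)/4\rfloor$. \qed

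\part{Complementary results}

\section{Relation with analytic complexity}\label{sect:compl}

Following Beloshapka (\cite{Be}), a function of $(x,y)$ is said to have \emph{finite analytic complexity} if it is obtained from $x$ and $y$ by finitely many additions and substitutions into analytic functions of one variable. Stepanova proved that this class is not stable under integration, and gave explicit examples of this phenomenon in three or more variables (\cite{St2}). Thm. A provides one in two variables, in which the whole differential has finite complexity.

\begin{cor}
The function $\Li_{2,2}(x,y)$ has infinite analytic complexity, whereas both of its partial derivatives have finite analytic complexity.
\end{cor}

\begin{proof}
A function of finite complexity is a $1$-superposition at a general point, so the first statement follows from Thm. A(a). The partial derivatives are $\Li_{1,2}(x,y)/x$ and $\Li_{2,1}(x,y)/y$. Their numerators are polynomials in the functions $\log,\Li_2,\Li_3$ evaluated at rational functions of $x,y$ (\cite{Le}, \S8.4.3; see also \cite{Go}, \S6.8). Products and quotients are expressed through addition, $\log$ and $\exp$.
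\end{proof}

\begin{rem}
(a) We do not know whether a germ having the symbol $S$ is always, at a general point, a $d$-superposition for $d=\max(1,\rk(S))$, up to products and terms of lower weight.

(b) The elements of $\mathfrak d$ kill all algebraic functions, so our method gives no information on the algebraic form of Hilbert's thirteenth problem. It also uses derivatives of all orders, and does not apply to superpositions of $C^q$ functions with $q$ finite.
\end{rem}

\appendix

\section{Background on derivations in characteristic $p$}\label{app}

The following identities are classical; they go back to Hochschild and Jacobson (see \cite{Ka1}, \S5).

\begin{lem}\label{lem:charp}
Let $E$ be a $\Delta$-field of characteristic $p$.

(a) If $D=\sum_jc_j\partial_j$ with $c_j\in E$, then $D^p-\sum_jc_j^p\partial_j^p\in\sum_jE\partial_j$.

(b) If $g\in E^\times$ and $a:=\partial_jg/g$, then $\partial_j^{p-1}a=\partial_j^pg/g-a^p$.
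\end{lem}

\begin{proof}
(a) Write $D^p=\sum_{1\leq|\gamma|\leq p}b_\gamma\partial^\gamma$ in the ring of linear differential operators. This operator acts as a derivation on the ring of differential polynomials in two indeterminates $y,z$. For $|\gamma|\geq2$ and $\gamma_j>0$, let $\gamma'$ be obtained by lowering $\gamma_j$ by $1$. The coefficient of $\partial_jy\cdot\partial^{\gamma'}z$ in $D^p(yz)$ is $\gamma_jb_\gamma$, and it must vanish. So $b_\gamma=0$ unless $\partial^\gamma$ is one of the $\partial_j$ or one of the $\partial_j^p$. The principal symbol of $D^p$ is $(\sum_jc_jt_j)^p=\sum_jc_j^pt_j^p$, which gives the coefficient of $\partial_j^p$.

(b) As operators, $\partial_j+a=g^{-1}\circ\partial_j\circ g$, so $(\partial_j+a)^p(1)=\partial_j^pg/g$. Multiplication operators commute with each other, so Jacobson's formula for the $p$-th power of a sum (\cite{Ja}, \S V.7) reduces to $(\partial_j+a)^p=\partial_j^p+\partial_j^{p-1}(a)+a^p$. It remains to apply this operator to $1$.
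\end{proof}

\end{document}
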